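\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\asdim}{\operatorname{asdim}_B}

\title[Amenability and hyperfiniteness beyond treeability]{Amenability, Measure-hyperfiniteness and Hyperfiniteness beyond Treeable Equivalence Relations}
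\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable Borel equivalence relation is amenable if and only if it is measure-hyperfinite, and that the hierarchy of $\alpha$-amenability of Jackson, Kechris and Louveau collapses to its first level. We then extend the theorem of Naryshkin and Vaccaro on treeable equivalence relations to a class modeled on finite products of hyperbolic graphs. For relations in this class, the following are equivalent:
\begin{enumerate}
\item hyperfiniteness,
\item hyper-u-amenability,
\item measure-hyperfiniteness together with a weak form of Borel boundedness.
\end{enumerate}
As a corollary, every topologically amenable action of a hyperbolic group on a $\sigma$-compact Polish space induces a hyperfinite equivalence relation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A countable Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. It is \emph{measure-hyperfinite} if, for each Borel probability measure, it becomes hyperfinite once a null set is discarded. Between these two properties lies \emph{amenability} in the sense of \cite{JKL} (Definition \ref{def:amenable}): hyperfinite relations are amenable, and amenable relations are measure-hyperfinite by the Connes--Feldman--Weiss theorem \cite{CFW}. Reversing these implications is a long-standing problem (see \cite[\S 6.2]{JKL} and \cite{Kec25}). Whether amenability implies hyperfiniteness is unknown even for \emph{treeable} relations, those generated by an acyclic Borel graph (\cite[\S 6.4.C]{JKL}).

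Naryshkin and Vaccaro \cite{NV} introduced a uniform version of amenability, called \emph{hyper-u-amenability}, and proved that it implies hyperfiniteness for treeable relations. In this paper we extend their theorem well beyond the treeable case, and we reverse the second of the two implications above in full generality. We begin with the latter result.

\begin{theoremintro}\label{thm:amenable}
A countable Borel equivalence relation is amenable if and only if it is measure-hyperfinite.
\end{theoremintro}

This was known for continuous actions with amenable stabilizers on $\sigma$-compact Polish spaces, by \cite[Appendix A]{FKSV}. The proof also settles the structure of the transfinite hierarchy of \emph{$\alpha$-amenability} of \cite[Definition 2.12]{JKL}, whose strictness is recorded as open in \cite[Section 2]{TT}.

\begin{corollaryintro}\label{cor:collapse}
Increasing unions of sequences of amenable countable Borel equivalence relations are amenable. For every countable ordinal $\alpha\ge 1$, all $\alpha$-amenable countable Borel equivalence relations are amenable.
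\end{corollaryintro}

Our criterion for hyperfiniteness concerns the relations that we call \emph{subhyperbolic} (Definition \ref{def:subhyperbolic}). These admit a bounded-to-one Borel homomorphism into a Borel graph of finite degree whose components are finite products of Gromov hyperbolic graphs. Treeable relations are subhyperbolic. So are the orbit equivalence relations of free actions of hyperbolic groups, which need not be treeable, as Kazhdan groups show (\cite{AS}).

\begin{theoremintro}\label{thm:main}
Let $E$ be a subhyperbolic countable Borel equivalence relation. The following are equivalent:
\begin{enumerate}
\item\label{main1} $E$ is hyperfinite,
\item\label{main2} $E$ is hyper-u-amenable,
\item\label{main3} $E$ is measure-hyperfinite and weakly Borel bounded.
\end{enumerate}
\end{theoremintro}

For treeable $E$, the implication \eqref{main2}$\Rightarrow$\eqref{main1} is \cite[Theorem 2]{NV}. The implication \eqref{main3}$\Rightarrow$\eqref{main1} weakens all three hypotheses of \cite[Corollary 4]{NV}, which are treeability, amenability and Borel boundedness. \emph{Weak} Borel boundedness (Definition \ref{def:bounded}) asks for domination at infinitely many coordinates, where the notion of \cite{BJ} asks for it at all but finitely many.

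Our first application extends \cite[Theorem 1]{NV}, which deals with free actions of virtually free groups. We write $E_\Gamma^X$ for the orbit equivalence relation of an action $\Gamma\curvearrowright X$.

\begin{corollaryintro}\label{cor:groups}
Let $\Gamma\curvearrowright X$ be a continuous action of a countable group on a $\sigma$-compact Polish space such that $E_\Gamma^X$ is measure-hyperfinite. Suppose that one of the following holds:
\begin{enumerate}
\item\label{gr1} $\Gamma$ is hyperbolic and all stabilizers are amenable,
\item\label{gr2} the action is free, and $\Gamma$ acts on hyperbolic graphs $Y_1,\dots,Y_k$ of finite degree so that the diagonal action on $Y_1\times\dots\times Y_k$ has finite vertex stabilizers.
\end{enumerate}
Then $E_\Gamma^X$ is hyperfinite.
\end{corollaryintro}

Item \eqref{gr1} covers all topologically amenable actions of hyperbolic groups on $\sigma$-compact Polish spaces (see \cite[Appendix A]{FKSV}). Among them are the boundary actions (\cite{Adams}), shown to be hyperfinite in \cite{MS}; see also \cite{NVhyp}. Item \eqref{gr2} applies to subgroups of finite products of hyperbolic groups and to the Burger--Mozes groups. For related results on Roller boundaries of products of trees and on generic Cantor actions, see \cite{Oya} and \cite{IS}.

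The second application is to Weiss' question, whether Borel actions of amenable groups are always hyperfinite. We refer to \cite{GMRS} for its current status. The treeable case of the following statement is \cite[Corollary 3]{NV}.

\begin{corollaryintro}\label{cor:weiss}
Let $\Gamma\curvearrowright X$ be a Borel action of a countable amenable group. If $E_\Gamma^X$ is subhyperbolic, then it is hyperfinite.
\end{corollaryintro}

We do not decide whether every amenable treeable relation is hyperfinite. By Theorem \ref{thm:main}, this problem is equivalent to asking whether such relations are weakly Borel bounded, and Theorem \ref{thm:test} shows that a single function has to be tested. By Corollary \ref{cor:collapse}, a positive answer would also solve the \emph{Union Problem} for treeable relations: a treeable increasing union of hyperfinite relations would be hyperfinite.

The main step towards Theorem \ref{thm:amenable} merges countably many sequences of almost invariant measures into a single one. Choosing a diagonal that is eventually the same on each class would require some form of Borel boundedness. We instead \emph{average} over an initial segment of the sequences, whose length changes by a bounded amount between two given equivalent points. An argument in the Baire space then reduces the theorem to compact sets, where a known Hahn--Banach argument applies (\cite{ADR}, \cite[Appendix A]{FKSV}).

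For Theorem \ref{thm:main}, the partial orientations used in \cite{NV} have no evident counterpart outside of trees. We replace them by a Borel rule that turns a vertex and a probability measure into a vertex, and takes boundedly many values when its input is perturbed. Seen from a vertex, a measure on a hyperbolic graph either gives substantial mass to one direction, or has a nearby center. This is a finitary form of a dichotomy familiar from \cite{Adams, Kai}. In the first case we follow that direction and stop at a marker, in the spirit of the long thin covers of \cite{BLR, Bar}. The number of outcomes is controlled by the finiteness argument for horofunctions of \cite{CP}. As in \cite{NV}, we pass from this local information to hyperfiniteness with the tools of \cite{CJMST}. Non-dominating families of functions play a similar role to ours in \cite{TV}.

\subsection*{Summary}
Section \ref{sec:prelim} collects definitions and quoted results. Section \ref{sec:amenable} proves Theorem \ref{thm:amenable} and Corollary \ref{cor:collapse}. Section \ref{sec:subhyp} introduces subhyperbolic relations and gives examples. Section \ref{sec:rule} constructs the rule just described, and Section \ref{sec:final} uses it to prove Theorem \ref{thm:main} and Corollaries \ref{cor:groups} and \ref{cor:weiss}.

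\section{Preliminaries}\label{sec:prelim}

\subsection{Borel equivalence relations and Borel graphs}
All Borel spaces are standard and all graphs are locally countable. For a Borel graph $\cG$, we write $\rho_\cG$ for its path metric, which may take the value $\infty$, and $E_\cG$ for its connectedness relation. We say that $\cG$ has \emph{finite degree} if the degrees of its vertices are uniformly bounded. Such a graph has a proper Borel coloring with finitely many colors (\cite[Proposition 4.6]{KST}).

By the Lusin--Novikov theorem (\cite[Theorem 18.10]{Kec95}), quantifying over a countable equivalence class preserves Borelness, and choices among countably many options can be made in a Borel way. We use this freely. In particular, a finite Borel equivalence relation has a Borel \emph{selector}, a map that is constant on each class and takes its value in that class. We also need the following fact.

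\begin{proposition}[{\cite[Proposition 1.3]{JKL}}]\label{prop:index}
Let $F\subseteq E$ be countable Borel equivalence relations. If $F$ is hyperfinite and each $E$-class contains finitely many $F$-classes, then $E$ is hyperfinite.
\end{proposition}

\subsection{Amenability and Borel boundedness}
Let $E$ be a countable Borel equivalence relation on $X$. A \emph{field} on $E$ is a Borel map $\lambda\colon E\to[0,1]$ such that $\lambda_x\coloneqq\lambda(x,\cdot)$ is a probability vector on $[x]_E$ for all $x\in X$.

\begin{definition}[\cite{JKL, NV}]\label{def:amenable}
The relation $E$ is \emph{amenable} if there are fields $\lambda_n$ on $E$ with $\|\lambda_{n,x}-\lambda_{n,y}\|_1\to0$ whenever $xEy$.

A Borel graph $\cH$ is \emph{u-amenable} if for all $s,\eps>0$ there is a field $\lambda$ on $E_\cH$ such that $\|\lambda_x-\lambda_y\|_1\le\eps$ whenever $\rho_\cH(x,y)\le s$. The relation $E$ is \emph{hyper-u-amenable} if the graph joining all distinct $E$-equivalent points is the union of an increasing sequence of u-amenable Borel graphs.
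\end{definition}

\begin{proposition}[{\cite[Lemma 3.3, Corollary 3.9, Proposition 3.10]{NV}}]\label{prop:NV}
\leavevmode
\begin{enumerate}
\item\label{nv1} Borel subgraphs of u-amenable graphs are u-amenable.
\item\label{nv2} If a countable group $\Gamma$ acts continuously on a $\sigma$-compact Polish space $X$ with amenable stabilizers, and $E_\Gamma^X$ is measure-hyperfinite, then $E_\Gamma^X$ is hyper-u-amenable.
\item\label{nv3} Borel actions of countable amenable groups have hyper-u-amenable orbit equivalence relations.
\end{enumerate}
\end{proposition}

\begin{definition}\label{def:bounded}
A map $\psi\colon X\to\bbN^\bbN$ is \emph{almost invariant} if $\psi(x)$ and $\psi(y)$ differ in only finitely many coordinates whenever $xEy$. The relation $E$ is \emph{weakly Borel bounded} if for every Borel $\phi\colon X\to\bbN^\bbN$ there is an almost invariant Borel map $\psi$ such that, for every $x\in X$, we have $\phi(x)(i)\le\psi(x)(i)$ for infinitely many $i$.
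\end{definition}

Requiring the inequality for all but finitely many $i$ gives \emph{Borel boundedness}, which holds for all hyperfinite relations (\cite{BJ}).

\subsection{Borel asymptotic dimension}
Let $\cH$ be a Borel graph on $X$. Following \cite{CJMST}, we write $\asdim(X,\rho_\cH)\le n$ if for every $s$ there is a Borel equivalence relation on $X$ whose classes have uniformly bounded $\rho_\cH$-diameter, and such that each $\rho_\cH$-ball of radius $s$ meets at most $n+1$ classes.

\begin{proposition}[{\cite[Theorem 7.3]{CJMST}}]\label{prop:union}
Let $\cH_0\subseteq\cH_1\subseteq\cdots$ be locally finite Borel graphs on $X$, each of finite Borel asymptotic dimension. Then $\bigcup_nE_{\cH_n}$ is hyperfinite.
\end{proposition}

\subsection{Hyperbolic graphs}
Let $Y$ be a connected graph with path metric $d$. We denote closed balls by $B(y,r)$, and we set
\[
I(a,b)\coloneqq\{u:d(a,u)+d(u,b)=d(a,b)\},\qquad (a|b)_o\coloneqq\tfrac12\bigl(d(o,a)+d(o,b)-d(a,b)\bigr).
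\]
The triangle inequality gives $d(o,a)-d(a,b)\le(a|b)_o\le d(o,a)$ and $|(a|b)_o-(a|b)_{o'}|\le d(o,o')$. For an integer $\delta\ge1$, the graph $Y$ is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{eq:hyp}
(a|c)_o\ge\min\{(a|b)_o,(b|c)_o\}-\delta
\end{equation}
for all vertices $o,a,b,c$. We record three standard consequences.

\begin{lemma}\label{lem:hyp}
Let $Y$ be $\delta$-hyperbolic.
\begin{enumerate}
\item\label{h1} If $p\in I(o,w)$, $p'\in I(o,w')$ and $d(o,p)=d(o,p')\le(w|w')_o$, then $d(p,p')\le4\delta$.
\item\label{h2} If $p\in I(o,w')$ and $d(o,u)\le d(o,p)\le(w|w')_o$, then every geodesic from $u$ to $w$ has a vertex $q$ with $d(p,q)\le8\delta$ and $d(q,w)=d(o,w)-d(o,p)$.
\item\label{h3} If $m\in I(z,z')$, then for every vertex $u$
\[
d(m,u)\le\max\{d(z,u)-d(z,m),\ d(z',u)-d(z',m)\}+2\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{h1} and \eqref{h2} let $t\coloneqq d(o,p)$.

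\eqref{h1} We have $(p|w)_o=(w'|p')_o=t$. Two applications of \eqref{eq:hyp} give $(p|p')_o\ge t-2\delta$, that is, $d(p,p')\le4\delta$.

\eqref{h2} Pick $q_0\in I(o,w)$ with $d(o,q_0)=t$. Then $d(p,q_0)\le4\delta$ by \eqref{h1}. Moreover
\[
d(w,u)\ge(o|u)_w\ge d(o,w)-t=d(w,q_0).
\]
Hence each geodesic from $u$ to $w$ has a vertex $q$ with $d(w,q)=d(w,q_0)$, and \eqref{h1} with base point $w$ gives $d(q,q_0)\le4\delta$.

\eqref{h3} Expanding the Gromov products in \eqref{eq:hyp} yields
\[
d(m,u)+d(z,z')\le\max\{d(z,u)+d(z',m),\ d(z',u)+d(z,m)\}+2\delta.
\]
Now subtract $d(z,z')=d(z,m)+d(m,z')$.
\end{proof}

\section{Amenability and measure-hyperfiniteness}\label{sec:amenable}

Throughout this section, $E$ is a countable Borel equivalence relation on $X$. By \cite{FM}, we have $E=E_\Gamma^X$ for a Borel action of a countable group $\Gamma$. After a change of topology (\cite[Theorem 7.8 and \S13.A]{Kec95}), we may assume that $X$ is a closed subset of $\bbN^\bbN$, that $\Gamma$ acts by homeomorphisms, and that the set $\{x:\gamma x=x\}$ is clopen for each $\gamma\in\Gamma$.

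Enumerate $\Gamma=\{g_1,g_2,\dots\}$, and let $S_r$ be the set of products $g_{i_1}^{\pm1}\cdots g_{i_m}^{\pm1}$ with $m\ge0$ and $i_1+\dots+i_m\le r$. These sets are finite and symmetric, they increase to $\Gamma$, and $S_rS_\ell\subseteq S_{r+\ell}$.

\subsection{Diagonalizing by averaging}

\begin{lemma}\label{lem:diagonal}
Let $\lambda^j_n$, for $j,n\ge1$, be fields on $E$. There are fields $\kappa_n$ on $E$ such that, whenever $xEx'$,
\[
\limsup_{n\to\infty}\|\kappa_{n,x}-\kappa_{n,x'}\|_1\le\limsup_{j\to\infty}\,\limsup_{n\to\infty}\|\lambda^j_{n,x}-\lambda^j_{n,x'}\|_1.
\]
\end{lemma}

\begin{proof}
Consider the Borel functions $a_j(y,z)\coloneqq\limsup_n\|\lambda^j_{n,y}-\lambda^j_{n,z}\|_1$ on $E$. Call an integer $r\ge1$ \emph{$n$-good at $x$} if
\begin{equation}\label{eq:good}
\|\lambda^j_{n,y}-\lambda^j_{n,z}\|_1\le a_j(y,z)+\frac1r\qquad\text{for all } j\le r\text{ and all } y,z\in S_rx.
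\end{equation}
Let $r_n(x)$ be the largest $r\le n$ that is $n$-good at $x$, or $1$ if there is none. The function $r_n$ is Borel. For fixed $x$ and $r$, condition \eqref{eq:good} consists of finitely many inequalities, each true for all large $n$. Therefore $r_n(x)\to\infty$ for every $x$.

Suppose that $x'\in S_\ell x$. If $r>\ell$ is $n$-good at $x$, then $r-\ell$ is $n$-good at $x'$, because $S_{r-\ell}x'\subseteq S_rx$. By symmetry,
\begin{equation}\label{eq:lip}
|r_n(x)-r_n(x')|\le\ell\qquad\text{for all } n.
\end{equation}
Define
\[
\kappa_{n,x}\coloneqq\frac1{r_n(x)}\sum_{j=1}^{r_n(x)}\lambda^j_{n,x}.
\]
Take $n$ so large that $r\coloneqq r_n(x)>\max\{1,\ell\}$. Then $r$ is $n$-good at $x$, and $x,x'\in S_rx$. By \eqref{eq:lip}, the uniform distributions on $\{1,\dots,r\}$ and on $\{1,\dots,r_n(x')\}$ are at $\ell^1$-distance at most $2\ell/r$. Hence
\[
\|\kappa_{n,x}-\kappa_{n,x'}\|_1\le\frac1r\sum_{j=1}^r\|\lambda^j_{n,x}-\lambda^j_{n,x'}\|_1+\frac{2\ell}r\le\frac1r\sum_{j=1}^ra_j(x,x')+\frac{2\ell+1}r.
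\]
As $n\to\infty$ we have $r\to\infty$. The numbers $a_j(x,x')$ lie in $[0,2]$, so the limit superior of their averages is at most $\limsup_ja_j(x,x')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:collapse}]
Suppose that $E=\bigcup_jE_j$ is an increasing union and that $(\lambda^j_n)_n$ witnesses amenability of $E_j$. Extended by zero, these are fields on $E$, and Lemma \ref{lem:diagonal} shows that $E$ is amenable.

For the second statement, recall the iterated Fr\'echet filters $\cF_\alpha$ of \cite{JKL}. The filter $\cF_1$ is the cofinite filter. For $\alpha>1$, the filter $\cF_\alpha$ lives on pairs $(j,i)$ and is determined by a sequence of ordinals $\alpha_j<\alpha$ through the formula
\[
\limsup_{\cF_\alpha}u=\limsup_{j\to\infty}\,\limsup_{\cF_{\alpha_j}}u(j,\cdot).
\]
The relation $E$ is $\alpha$-amenable if there are fields $\lambda_i$ with $\|\lambda_{i,x}-\lambda_{i,x'}\|_1\to0$ along $\cF_\alpha$ whenever $xEx'$. We claim that for any family of fields $(\lambda_i)$, indexed by the underlying set of $\cF_\alpha$, there are fields $\kappa_n$ with
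\[
\limsup_n\|\kappa_{n,x}-\kappa_{n,x'}\|_1\le\limsup_{\cF_\alpha}\|\lambda_{i,x}-\lambda_{i,x'}\|_1\qquad\text{whenever } xEx'.
\]
This is trivial for $\alpha=1$. For $\alpha>1$, apply the inductive hypothesis to each family $(\lambda_{(j,i)})_i$, and then Lemma \ref{lem:diagonal} to the resulting sequences.
\end{proof}

\subsection{Compact sets}
The next lemma is a variant of results in \cite{ADR} and \cite[Appendix A]{FKSV}. We include a proof, since we need the conclusion on a neighborhood and for arbitrary stabilizers.

\begin{lemma}\label{lem:compact}
Suppose that $E$ is measure-hyperfinite. Let $K\subseteq X$ be compact, let $S\subseteq\Gamma$ be finite, and let $\eps>0$. There are an open set $U\supseteq K$ and a field $\lambda$ on $E$ such that $\|\lambda_x-\lambda_{sx}\|_1<\eps$ for all $x\in U$ and $s\in S$.
\end{lemma}

\begin{proof}
We may assume that $K$ and $S$ are nonempty. For a map $\gamma\colon X\to\Gamma$, let $\lambda^\gamma_x$ be the point mass at $\gamma(x)x$. Let $\cP$ be the set of finite convex combinations of fields $\lambda^\gamma$ with $\gamma$ locally constant. For $\lambda\in\cP$ put
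\[
e_\lambda(x)\coloneqq\sum_{s\in S}\|\lambda_x-\lambda_{sx}\|_1.
\]
This expression is convex in $\lambda$. It is locally constant in $x$, because $gx=hx$ is a clopen condition for all $g,h\in\Gamma$. It therefore suffices to find $\lambda\in\cP$ with $e_\lambda<\eps$ on $K$.

Suppose there is none. Then the convex set $\{u\in C(K):u\ge e_\lambda|_K\text{ for some }\lambda\in\cP\}$ is disjoint from the open convex set $\{u\in C(K):\max u<\eps\}$. Separate them by a nonzero functional that is larger on the first set. It is positive, as the second set is closed under subtracting nonnegative functions. After normalizing, we obtain a probability measure $\mu$ on $K$ with
\begin{equation}\label{eq:HB}
\int e_\lambda\,d\mu\ge\eps\qquad\text{for all }\lambda\in\cP.
\end{equation}

Let $\bar\mu\coloneqq\mu+\sum_{s\in S}s_*\mu$ and $\eps'\coloneqq\eps/(4|S|)$. The relation $E$ is hyperfinite on a $\bar\mu$-conull Borel set, and this set contains $\{x\}\cup Sx$ for $\mu$-almost every $x$. So there is a finite Borel equivalence relation $F\subseteq E$ such that $Sx\subseteq[x]_F$ for all $x$ outside a set of $\mu$-measure less than $\eps'$. Write a Borel selector for $F$ as $x\mapsto\gamma_0(x)x$, with $\gamma_0\colon X\to\Gamma$ Borel. Clopen sets are dense in the measure algebra of $\bar\mu$, so some locally constant $\gamma$ agrees with $\gamma_0$ outside a set of $\bar\mu$-measure less than $\eps'$. Then $e_{\lambda^\gamma}$ vanishes outside a set of $\mu$-measure less than $2\eps'$. Since $e_{\lambda^\gamma}\le2|S|$, this contradicts \eqref{eq:HB}.
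\end{proof}

\subsection{From compact sets to the whole space}

\begin{proof}[Proof of Theorem \ref{thm:amenable}]
Amenable relations are measure-hyperfinite by \cite{CFW} (see \cite[Proposition 2.13]{JKL}). Conversely, let $E$ be measure-hyperfinite.

Fix a finite set $S\subseteq\Gamma$ and $\eps>0$. Call $A\subseteq X$ \emph{tame} if there are fields $\lambda_n$ on $E$ such that
\[
\limsup_n\|\lambda_{n,x}-\lambda_{n,sx}\|_1\le\eps\qquad\text{for all } x\in A\text{ and } s\in S.
\]
Subsets of tame sets are tame. By Lemma \ref{lem:diagonal}, the union of an increasing sequence of tame sets is tame. By Lemma \ref{lem:compact}, every compact set has a tame open neighborhood.

We claim that $X$ is tame. Otherwise, set $X_0\coloneqq X$. Given a set $X_i$ that is not tame, write it as the increasing union of the sets $\{x\in X_i:x(i)\le k\}$, for $k\in\bbN$. There is then $k_i$ such that
\[
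X_{i+1}\coloneqq\{x\in X_i:x(i)\le k_i\}
\]
is not tame. The set $K\coloneqq\bigcap_iX_i$ is compact, so it has a tame open neighborhood $U$. No $X_i$ is contained in $U$, hence we can pick $x_i\in X_i\setminus U$ for each $i$. Every coordinate is bounded along the sequence $(x_i)$, so a subsequence converges. Its limit lies in $K$, as each $X_i$ is closed in $\bbN^\bbN$, and it lies outside $U$. This contradiction proves the claim.

Apply the claim with $S=S_j$ and $\eps=1/j$ to get fields $(\lambda^j_n)_n$, for each $j\ge1$. The fields $\kappa_n$ provided by Lemma \ref{lem:diagonal} witness that $E$ is amenable.
\end{proof}

\section{Subhyperbolic equivalence relations}\label{sec:subhyp}

In this section we define the class of relations appearing in Theorem \ref{thm:main} and give the examples needed for the applications.

\begin{definition}\label{def:subhyperbolic}
A Borel graph $\cG$ of finite degree on $Y$ is \emph{product-hyperbolic} if there are $k,\delta\ge1$ and a partition of its edges into symmetric Borel sets $R_1,\dots,R_k$ with the following property. Each component of $\cG$ is isomorphic to a Cartesian product $Y_1\times\dots\times Y_k$ of $\delta$-hyperbolic graphs, in such a way that $R_i$ corresponds to the edges that change the $i$-th coordinate.

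A countable Borel equivalence relation $E$ on $X$ is \emph{subhyperbolic} if there are such a graph $\cG$ and a Borel map $\iota\colon X\to Y$, whose fibers have uniformly bounded finite size, such that $xEx'$ implies $\iota(x)\,E_\cG\,\iota(x')$.
\end{definition}

The class of subhyperbolic relations is closed under Borel subrelations, restrictions and finite products.

Given $\cG$ as above, let $d_i(y,y')$ be the least number of $R_i$-edges on a path from $y$ to $y'$. This is the distance between the $i$-th coordinates, and it is a Borel function on $E_\cG$. We equip $Y$ with the extended metric
\begin{equation}\label{eq:metric}
d\coloneqq\max_{i\le k}d_i.
\end{equation}
Then $d\le\rho_\cG\le kd$, and $d$-balls are products of balls in the factors.

\subsection{Examples}

\begin{proposition}\label{prop:treeable}
Treeable countable Borel equivalence relations are subhyperbolic.
\end{proposition}

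\begin{proof}
Let $E$ be generated by an acyclic Borel graph on $X$. By \cite{FM}, this graph has a proper Borel edge coloring $c$ with values in $\bbN$. On $X\times\bbN$, join $(x,n)$ to $(x,n+1)$ for all $x$ and $n$, and join $(x,c(e))$ to $(x',c(e))$ for each edge $e=\{x,x'\}$. The resulting graph is acyclic and has degree at most $3$. Take $\iota(x)\coloneqq(x,0)$.
\end{proof}

\begin{proposition}\label{prop:actions}
Let $\Gamma\curvearrowright X$ be a Borel action of a countable group. Then $E_\Gamma^X$ is subhyperbolic in each of the following cases:
\begin{enumerate}
\item\label{act1} $\Gamma$ is hyperbolic and all stabilizers are finite,
\item\label{act2} the action is free and $\Gamma$ is as in Corollary \ref{cor:groups}\eqref{gr2}.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{act1} Consider the Schreier graph on $X$ for a finite generating set. Its components are Schreier graphs of $\Gamma$ modulo finite subgroups. They are quasi-isometric to $\Gamma$, hence hyperbolic. A hyperbolic group has finitely many conjugacy classes of finite subgroups (\cite[Theorem III.$\Gamma$.3.2]{BH}), so one $\delta$ works for all components.

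\eqref{act2} Let $P\coloneqq Y_1\times\dots\times Y_k$. If $T\subseteq P$ meets each $\Gamma$-orbit exactly once, then $X\times T$ meets each orbit of the diagonal action on $X\times P$ in a nonempty finite set. The orbit space $Y\coloneqq(X\times P)/\Gamma$ is therefore standard Borel. The edges of the graphs $\{x\}\times P$, partitioned by coordinate, descend to $Y$. Since the action on $X$ is free, each $\{x\}\times P$ is mapped isomorphically onto a component. Fix $p\in P$ and let $\iota(x)$ be the orbit of $(x,p)$. Then $\iota(\gamma x)$ is the orbit of $(x,\gamma^{-1}p)$, so it lies in the component of $\iota(x)$. The nonempty fibers of $\iota$ have the size of the stabilizer of $p$.
\end{proof}

\section{From measures to vertices}\label{sec:rule}

Here we build the rule announced in the introduction. We first work in a single hyperbolic graph, where we attach to a vertex and a measure a thin pointed set, called a track. Lemma \ref{lem:stable} shows that nearby data produce boundedly many tracks, up to differences far from the base point. In Proposition \ref{prop:rule} we pass to products and select a vertex on each track.

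\subsection{Tracks in a hyperbolic graph}
In this subsection, $Y$ is a $\delta$-hyperbolic graph of degree at most $\Delta$. Fix integers $r\ge8\delta$ and $L\ge2r$, and set
\[
D\coloneqq2L+2r+\delta,\qquad\eta\coloneqq\frac1{72D}.
\]
Let $y$ be a vertex and $\nu$ a probability measure on the vertices. A vertex $w$ is a \emph{target} of $(y,\nu)$ if
\[
\nu(\{v:(v|w)_y\ge D\})\ge\tfrac14.
\]
In that case $d(y,w)\ge D$. The pair $(y,\nu)$ is \emph{directed} if it has a target, and \emph{balanced} otherwise.

Suppose that $(y,\nu)$ is balanced, and define
\[
f_{y,\nu}(u)\coloneqq\sum_v\nu(v)\bigl(d(u,v)-d(y,v)\bigr),\qquad g_{y,\nu}(z)\coloneqq\sup_u\bigl(d(z,u)-4f_{y,\nu}(u)\bigr).
\]
We have $d(u,v)-d(y,v)=d(y,u)-2(u|v)_y$ and $(u|v)_y\le d(y,u)$. As $u$ is not a target, it follows that $f_{y,\nu}(u)\ge\frac12d(y,u)-2D$. Consequently
\[
d(z,u)-4f_{y,\nu}(u)\le d(z,y)-d(y,u)+8D,
\]
while for $u=y$ the left-hand side equals $d(z,y)$. So the supremum defining $g_{y,\nu}(z)$ is attained in $B(y,8D)$. Moreover $g_{y,\nu}(z)\ge d(z,y)$ and $g_{y,\nu}(y)\le8D$. Thus $g_{y,\nu}$ attains its minimum, and all its minimizers lie in $B(y,8D)$.

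\begin{definition}
A \emph{track} of $(y,\nu)$ is a pair $(z,Z)$ of the following form.
\begin{enumerate}
\item If $(y,\nu)$ is directed, then $Z=I(y,w)$ for some target $w$, and $z\in Z$ satisfies $d(y,z)=L+r$.
\item If $(y,\nu)$ is balanced, then $z$ is a minimizer of $g_{y,\nu}$ and $Z=\{z\}$.
\end{enumerate}
\end{definition}

Every pair $(y,\nu)$ has a track. For each track $(z,Z)$, the set $Z$ is finite and contains $z$, and $d(y,z)\le8D$.

\begin{lemma}\label{lem:thin}
If $(z,Z)$ is a track and $p$ is a vertex, then $Z\cap B(p,4r)$ is covered by $8$ sets of diameter at most $2r$.
\end{lemma}

\begin{proof}
We may assume that $Z=I(y,w)$. Lemma \ref{lem:hyp}\eqref{h1} gives $d(a,b)\le|d(y,a)-d(y,b)|+4\delta$ for $a,b\in Z$. On $B(p,4r)$ the function $d(y,\cdot)$ takes values in an interval of length $8r$. Split this interval into $8$ intervals of length $r$.
\end{proof}

\begin{lemma}\label{lem:stable}
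There is a constant $C_0$, depending only on $\delta$ and $\Delta$, with the following property. For each vertex $x$ and probability measure $\mu$, there is a family $\cW$ of at most $C_0$ pairs $(p,W)$ such that, whenever
\begin{equation}\label{eq:close}
d(x,y)\le r\quad\text{and}\quad\|\mu-\nu\|_1\le\eta,
\end{equation}
every track $(z,Z)$ of $(y,\nu)$ satisfies $d(z,p)\le2r$ and $Z\cap B(p,L)=W$ for some $(p,W)\in\cW$.
\end{lemma}

\begin{proof}
Let $V\coloneqq(\Delta+1)^{9\delta}$, which bounds the size of balls of radius $9\delta$. We show that $C_0\coloneqq V+5(16\delta+1)^{2V}$ works.

\textbf{Balanced pairs.} Let $(y,\nu)$ and $(y',\nu')$ be balanced pairs satisfying \eqref{eq:close}, with associated functions $f,g$ and $f',g'$. Let $z$ and $z'$ minimize $g$ and $g'$, respectively. With $c\coloneqq\sum_v\nu'(v)(d(y',v)-d(y,v))$ we have
\[
|f(u)-f'(u)-c|=\Bigl|\sum_v(\nu(v)-\nu'(v))\bigl(d(u,v)-d(y,v)\bigr)\Bigr|\le2\eta\,d(y,u).
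\]
The suprema defining $g$ and $g'$ are both attained in $B(y,9D)$, since $d(y,y')\le2r\le D$. Hence $|g'-g-4c|\le72\eta D=1$ everywhere, and so $g(z')\le g(z)+2$.

Let $\ell\coloneqq\lfloor d(z,z')/2\rfloor$ and pick $m\in I(z,z')$ with $d(z,m)=\ell$. By Lemma \ref{lem:hyp}\eqref{h3},
\[
g(z)\le g(m)\le\max\{g(z),g(z')\}-\ell+2\delta\le g(z)+2-\ell+2\delta.
\]
Thus $d(z,z')\le2\ell+1\le4\delta+5\le9\delta$. All tracks of balanced pairs satisfying \eqref{eq:close} therefore lie in one ball $B(p,9\delta)$. As $9\delta\le2r\le L$, they are accounted for by the at most $V$ pairs $(p,\{z\})$ with $z\in B(p,9\delta)$.

\textbf{Directed pairs.} Let $T$ be the set of all targets of pairs satisfying \eqref{eq:close}. For $w\in T$, the set
\[
A_w\coloneqq\{v:(v|w)_x\ge D-r\}
\]
has $\mu(A_w)\ge\frac14-\eta\ge\frac15$. Choose a maximal subset $T_0\subseteq T$ for which the sets $A_w$ are pairwise disjoint. Then $|T_0|\le5$. For each $w\in T$ there is $w_0\in T_0$ such that $A_w$ meets $A_{w_0}$, and \eqref{eq:hyp} gives
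\begin{equation}\label{eq:direction}
(w|w_0)_x\ge D-r-\delta=2L+r.
\end{equation}

Fix $w_0\in T_0$. On a geodesic from $x$ to $w_0$, let $p^-$, $p$ and $p^+$ be the vertices at distance $r$, $L+r$ and $2L+r$ from $x$. Consider a track $(z,I(y,w))$ of a pair satisfying \eqref{eq:close}, with $w$ as in \eqref{eq:direction}. It suffices to show that $d(z,p)\le2r$, and that there are at most $(16\delta+1)^{2V}$ possibilities for $I(y,w)\cap B(p,L)$.

By Lemma \ref{lem:hyp}\eqref{h2}, a geodesic from $y$ to $w$ through $z$ has a vertex $q$ with $d(p,q)\le8\delta$ and $d(q,w)=d(x,w)-L-r$. Since $d(z,w)=d(y,w)-L-r$, we get $d(z,q)\le r$. Hence $d(z,p)\le r+8\delta\le2r$.

Now let $u\in B(p,L)$. Then $d(x,u)\le d(x,p^+)$, so by Lemma \ref{lem:hyp}\eqref{h2} every geodesic from $u$ to $w$ meets $B(p^+,8\delta)$. Also $p^-\in I(x,p)$ and $d(x,y)\le d(x,p^-)=r\le(u|p)_x$. By the same lemma, every geodesic from $y$ to $u$ meets $B(p^-,8\delta)$. It follows that
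\[
d(y,u)+d(u,w)=\min_{a\in B(p^-,8\delta)}\bigl(d(y,a)+d(a,u)\bigr)+\min_{b\in B(p^+,8\delta)}\bigl(d(u,b)+d(b,w)\bigr).
\]
Up to an additive constant, the function $u\mapsto d(y,u)+d(u,w)$ on $B(p,L)$ is therefore determined by the two functions
\[
a\mapsto d(y,a)-d(y,p^-)\ \text{ on } B(p^-,8\delta),\qquad b\mapsto d(b,w)-d(p^+,w)\ \text{ on } B(p^+,8\delta).
\]
These take integer values in $[-8\delta,8\delta]$, so there are at most $(16\delta+1)^{2V}$ choices for them. Finally, $I(y,w)\cap B(p,L)$ is nonempty, as it contains $z$. It is thus exactly the set of minimizers of $u\mapsto d(y,u)+d(u,w)$ on $B(p,L)$.
\end{proof}

\subsection{The Borel rule}
The essential feature of the next statement is that $C$ does not depend on $r$. It also matters that $M$ and $\eta$ do not depend on the measures $\nu_x$.

\begin{proposition}\label{prop:rule}
Let $\cG$ be a product-hyperbolic Borel graph on $Y$, with metric $d$ as in \eqref{eq:metric}. There is $C\in\bbN$ such that for every $r\in\bbN$ there are $M\in\bbN$ and $\eta>0$ with the following property.

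Let $\iota\colon X\to Y$ be Borel, and let $x\mapsto\nu_x$ be a Borel assignment of a probability measure on the component of $\iota(x)$. Then there is a Borel map $\pi\colon X\to Y$ such that, for every $x\in X$,
\begin{enumerate}
\item\label{rule1} $d(\iota(x),\pi(x))\le M$,
\item\label{rule2} $\pi$ takes at most $C$ values on $\{x'\in X:d(\iota(x),\iota(x'))\le r,\ \|\nu_x-\nu_{x'}\|_1\le\eta\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k$ and $\delta$ be as in Definition \ref{def:subhyperbolic}, let $\Delta$ bound the degrees in $\cG$, and set $C\coloneqq(8C_0)^k$. We may assume that $r\ge8\delta$. Fix a Borel map $\chi\colon Y\to\{1,\dots,m\}$ that gives different colors to distinct points at $d$-distance at most $2r$. Set $L\coloneqq2r(m+1)$, let $D$ and $\eta$ be as in the previous subsection, and set $M\coloneqq9D$.

For a finite subset $Z$ of a component, define $N(Z)\subseteq Z$ greedily. For $j=1,\dots,m$ in turn, add to $N(Z)$ all points of $Z$ of color $j$ that are at distance more than $2r$ from the points added at earlier steps. Distinct points of $N(Z)$ are more than $2r$ apart, and each point of $Z$ is within $2r$ of $N(Z)$. By induction on $\chi(u)$, whether $u\in N(Z)$ depends only on $Z\cap B(u,2r(\chi(u)-1))$. Therefore
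\begin{equation}\label{eq:local}
N(Z)\cap B(p,4r)=N(Z\cap B(p,L))\cap B(p,4r)\qquad\text{for all } p\in Y.
\end{equation}

Given $x\in X$, identify the component of $\iota(x)$ with $Y_1\times\dots\times Y_k$. For each $i$, choose a track $(z_i,Z_i)$ of the pair formed by the $i$-th coordinate of $\iota(x)$ and the $i$-th marginal of $\nu_x$. Put
\[
z(x)\coloneqq(z_1,\dots,z_k),\qquad Z(x)\coloneqq Z_1\times\dots\times Z_k,
\]
and choose $\pi(x)\in N(Z(x))$ within distance $2r$ of $z(x)$. There are countably many possible triples $(z(x),Z(x),\pi(x))$. The conditions on them are expressed through $\chi$, $\nu_x$ and the Borel functions $d_i$, with quantifiers ranging over the component. So the choices can be made in a Borel way. Item \eqref{rule1} holds because $8D+2r\le M$.

For \eqref{rule2}, fix $x$. Passing to marginals does not increase $\ell^1$-distances, so we can apply Lemma \ref{lem:stable} in each factor and take products. This gives at most $C_0^k$ pairs $(p,W)$ such that each $x'$ as in \eqref{rule2} satisfies
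\[
d(z(x'),p)\le2r\quad\text{and}\quad Z(x')\cap B(p,L)=W
\]
for one of them. By \eqref{eq:local}, the point $\pi(x')$ then belongs to
\[
N(Z(x'))\cap B(p,4r)=N(W)\cap B(p,4r).
\]
This set depends only on $(p,W)$. It has at most $8^k$ elements, because by Lemma \ref{lem:thin} the set $Z(x')\cap B(p,4r)$ is covered by $8^k$ sets of diameter at most $2r$.
\end{proof}

\section{Finite Borel asymptotic dimension and hyperfiniteness}\label{sec:final}

We apply Proposition \ref{prop:rule} in two ways. The first gives finite Borel asymptotic dimension, which was obtained for acyclic graphs in \cite[Theorem 5.2]{NV}.

\begin{theorem}\label{thm:asdim}
Let $\cG$ be a product-hyperbolic Borel graph on $Y$ and let $\cH$ be a u-amenable Borel graph on $X$. Suppose that $\iota\colon X\to Y$ is a Borel map with fibers of uniformly bounded finite size, and that there is $\ell\in\bbN$ such that $d(\iota(x),\iota(x'))\le\ell$ for all $\cH$-adjacent $x,x'$. Then $\asdim(X,\rho_\cH)<\infty$.
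\end{theorem}

\begin{proof}
Let $C$ be given by Proposition \ref{prop:rule}. Fix $s\in\bbN$, and take $M$ and $\eta$ for $r\coloneqq\ell s$. Choose a field $\lambda$ on $E_\cH$ with $\|\lambda_x-\lambda_{x'}\|_1\le\eta$ whenever $\rho_\cH(x,x')\le s$. Let $\pi$ be the map associated with $\nu_x\coloneqq\iota_*\lambda_x$. It takes at most $C$ values on each $\rho_\cH$-ball of radius $s$.

Each fiber of $\pi$ is sent by $\iota$ into a $d$-ball of radius $M$. Hence there is $n\in\bbN$ bounding the size of all these fibers. Let $F$ be the Borel equivalence relation generated by the pairs $(x,x')$ with $\pi(x)=\pi(x')$ and $\rho_\cH(x,x')\le2s$. Its classes have $\rho_\cH$-diameter at most $2sn$. Two points in a ball of radius $s$ with the same image under $\pi$ are $F$-equivalent, so such a ball meets at most $C$ classes. Thus $\asdim(X,\rho_\cH)\le C-1$.
\end{proof}

The second application needs no uniformity. It combines Theorem \ref{thm:amenable} with the finite index argument by which hyperfiniteness is deduced from finite dimension in \cite{CJMST}.

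\begin{theorem}\label{thm:test}
Let $E$ be a subhyperbolic, measure-hyperfinite countable Borel equivalence relation on $X$. There is a Borel map $\phi\colon X\to\bbN^\bbN$ such that, for every almost invariant Borel map $\psi\colon X\to\bbN^\bbN$, the relation $E$ is hyperfinite on the saturation of
\[
X_\psi\coloneqq\{x\in X:\phi(x)(i)\le\psi(x)(i)\text{ for infinitely many } i\}.
\]
\end{theorem}

\begin{proof}
Let $\cG$ and $\iota$ witness that $E$ is subhyperbolic, and abbreviate $d(\iota(x),\iota(x'))$ as $d(x,x')$. Subsets of $X$ of finite $d$-diameter are finite. By Theorem \ref{thm:amenable}, there are fields $\lambda_n$ witnessing that $E$ is amenable. Let $\phi(x)(i)$ be the least $m$ such that
\[
\|\lambda_{n,x}-\lambda_{n,x'}\|_1\le\frac1{i+1}\qquad\text{for all } n\ge m\text{ and all } x'\in[x]_E\text{ with } d(x,x')\le i.
\]

Let $C$ be given by Proposition \ref{prop:rule}. Starting from $b_0\coloneqq0$, define recursively $r_j\coloneqq j+b_j$ and $b_{j+1}\coloneqq2(b_j+M_j)$, where $M_j$ and $\eta_j$ are the constants of that proposition for $r_j$. Fix a strictly increasing sequence of integers $s_j\ge\max\{r_j,1/\eta_j\}$.

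Given $\psi$, let $xF_jx'$ mean that $xEx'$ and $\psi(x)(i)=\psi(x')(i)$ for all $i\ge j$. The equivalence relations $F_j$ increase to $E$. Since $s_j\ge j$, the function
\[
n_j(x)\coloneqq\max\{\psi(x)(i):s_j\le i<s_{j+1}\}
\]
is $F_j$-invariant. Let $\pi_j$ be the map given by Proposition \ref{prop:rule} for $r_j$ and the measures $\iota_*\lambda_{n_j(x),x}$.

We now define an increasing sequence of Borel equivalence relations $E_j\subseteq F_j$ such that the $E_j$-classes have $d$-diameter at most $b_j$. Let $E_0$ be equality. Given $E_j$, which is finite, choose a Borel selector $\sigma_j$ for it and set
\[
xE_{j+1}x'\iff xF_jx'\ \text{ and }\ \pi_j(\sigma_j(x))=\pi_j(\sigma_j(x')).
\]
Then $E_j\subseteq E_{j+1}\subseteq F_{j+1}$, and the $E_{j+1}$-classes have diameter at most $2(b_j+M_j)=b_{j+1}$. The relation $E_\infty\coloneqq\bigcup_jE_j$ is hyperfinite.

Let $x\in X_\psi$ and let $P\subseteq[x]_E$ be finite. For infinitely many $j$ there is $i\in[s_j,s_{j+1})$ with $\phi(x)(i)\le\psi(x)(i)\le n_j(x)$. Fix such $j$ and $i$, with $j$ so large that all points of $P$ are $F_j$-equivalent to $x$ and within distance $j$ of $x$. Each $x'\in\sigma_j(P)$ is then $F_j$-equivalent to $x$, so $n_j(x')=n_j(x)$. It also satisfies $d(x,x')\le j+b_j=r_j\le i$. By the definition of $\phi$,
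\[
\|\lambda_{n_j(x),x}-\lambda_{n_j(x'),x'}\|_1\le\frac1{i+1}\le\eta_j.
\]
So $\pi_j$ takes at most $C$ values on $\sigma_j(P)$, and $P$ meets at most $C$ classes of $E_{j+1}$.

As $P$ was arbitrary, $[x]_E$ contains at most $C$ classes of $E_\infty$. The conclusion follows from Proposition \ref{prop:index}.
\end{proof}

It remains to deduce the statements from the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $E$ is hyperfinite. The graph joining distinct equivalent points of a finite Borel equivalence relation is u-amenable, as the uniform measures on the classes show. Hence \eqref{main2} holds. Item \eqref{main3} holds by \cite{BJ}.

Assume \eqref{main2}, as witnessed by u-amenable graphs $\cH'_0\subseteq\cH'_1\subseteq\cdots$, and let $\cG$ and $\iota$ witness that $E$ is subhyperbolic. Let $\cH_n$ consist of the edges $(x,x')$ of $\cH'_n$ with $d(\iota(x),\iota(x'))\le n$. These graphs are locally finite and increasing, and $\bigcup_nE_{\cH_n}=E$. They are u-amenable by Proposition \ref{prop:NV}\eqref{nv1}, so they have finite Borel asymptotic dimension by Theorem \ref{thm:asdim}. Proposition \ref{prop:union} gives \eqref{main1}.

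Assume \eqref{main3}, and let $\phi$ be as in Theorem \ref{thm:test}. Weak Borel boundedness provides $\psi$ with $X_\psi=X$, so $E$ is hyperfinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
In both cases $E_\Gamma^X$ is hyper-u-amenable, by Proposition \ref{prop:NV}\eqref{nv2}. Case \eqref{gr2} then follows from Proposition \ref{prop:actions}\eqref{act2} and Theorem \ref{thm:main}.

In case \eqref{gr1}, the points with finite stabilizer form an invariant Borel set. On it, $E_\Gamma^X$ is hyperfinite by Proposition \ref{prop:actions}\eqref{act1} and Theorem \ref{thm:main}. An infinite amenable subgroup $H$ of a hyperbolic group is virtually cyclic and has finite index in its normalizer (\cite[Chapter 8]{GH}). So there are countably many such $H$, and for each of them $E_\Gamma^X$ has finite classes on the set of points with stabilizer $H$. It follows that $E_\Gamma^X$ has a Borel transversal on the set of points with infinite stabilizer, and is hyperfinite there as well.
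\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weiss}]
Combine Proposition \ref{prop:NV}\eqref{nv3} with Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{CJMST23}

\bibitem[Ada94]{Adams} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology \textbf{33} (1994), 765--783.

\bibitem[AS90]{AS} S. Adams and R. Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. \textbf{112} (1990), 271--287.

\bibitem[ADR00]{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. \textbf{36}, Geneva, 2000.

\bibitem[Bar17]{Bar} A. Bartels, \emph{Coarse flow spaces for relatively hyperbolic groups}, Compos. Math. \textbf{153} (2017), 745--779.

\bibitem[BLR08]{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{Equivariant covers for hyperbolic groups}, Geom. Topol. \textbf{12} (2008), 1799--1882.

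\bibitem[BJ07]{BJ} C. Boykin and S. Jackson, \emph{Borel boundedness and the lattice rounding property}, Contemp. Math. \textbf{425} (2007), 113--126.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CJMST23]{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. \textbf{172} (2023), 3175--3226.

\bibitem[CFW81]{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.

\bibitem[CP01]{CP} M. Coornaert and A. Papadopoulos, \emph{Horofunctions and symbolic dynamics on Gromov hyperbolic groups}, Glasg. Math. J. \textbf{43} (2001), 425--456.

\bibitem[FM77]{FM} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--324.

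\bibitem[FKSV21]{FKSV} J. Frisch, A. Kechris, F. Shinko and Z. Vidny\'anszky, \emph{Realizations of countable Borel equivalence relations}, arXiv:2109.12486.

\bibitem[GH90]{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem[GMRS26]{GMRS} J. Greb\'ik, A. Marks, V. Rozho\v{n} and F. Shinko, \emph{Borel dimension growth and hyperfiniteness}, arXiv:2608.22565.

\bibitem[IS24]{IS} S. Iyer and F. Shinko, \emph{Asymptotic dimension and hyperfiniteness of generic Cantor actions}, arXiv:2409.03078.

\bibitem[JKL02]{JKL} S. Jackson, A. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. \textbf{2} (2002), 1--80.

\bibitem[Kai04]{Kai} V. Kaimanovich, \emph{Boundary amenability of hyperbolic spaces}, Contemp. Math. \textbf{347} (2004), 83--111.

\bibitem[Kec95]{Kec95} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

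\bibitem[Kec25]{Kec25} A. Kechris, \emph{The theory of countable Borel equivalence relations}, Cambridge Tracts in Math. \textbf{234}, 2025.

\bibitem[KST99]{KST} A. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem[MS20]{MS} T. Marquis and M. Sabok, \emph{Hyperfiniteness of boundary actions of hyperbolic groups}, Math. Ann. \textbf{377} (2020), 1129--1153.

\bibitem[NV25a]{NVhyp} P. Naryshkin and A. Vaccaro, \emph{Hyperfiniteness and Borel asymptotic dimension of boundary actions of hyperbolic groups}, Math. Ann. \textbf{392} (2025), 197--208.

\bibitem[NV25b]{NV} P. Naryshkin and A. Vaccaro, \emph{Hyper-u-amenablity and hyperfiniteness of treeable equivalence relations}, arXiv:2507.07891.

\bibitem[Oya26]{Oya} K. Oyakawa, \emph{Borel complexity for product of trees and commuting partial maps}, arXiv:2609.34068.

\bibitem[TV21]{TV} S. Todorcevic and Z. Vidny\'anszky, \emph{A complexity problem for Borel graphs}, Invent. Math. \textbf{226} (2021), 225--249.

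\bibitem[TT26]{TT} A. Tserunyan and R. Tucker-Drob, \emph{Amenable subrelations of treeable equivalence relations and applications to anti-treeability}, arXiv:2610.32038.

\end{thebibliography}

\end{document}
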